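\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\def\pa{\partial}
\def\les{\lesssim}
\def\Lb{\underline{L}}
\def\R{\mathbb{R}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Remark}{Remark}[section]

\begin{document}

\title{On the focusing semilinear wave equations with small power:\\ blow up without sign conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Using weighted multipliers attached to null hyperplanes, we prove that every nonzero compactly supported finite energy solution of $\pa_t^2\phi-\Delta\phi=|\phi|^{p-1}\phi$ in $\R^{1+d}$, $d\geq 2$, blows up in finite time when $1<p\leq \frac{d+1}{d-1}$. Nothing is assumed on the sign, size, energy or symmetry of the data. In three space dimensions this range is optimal, as nonzero global solutions with compactly supported data exist for every $p>2$. The critical power is therefore $2$, in contrast with the power $1+\sqrt2$ found by John for the nonlinearity $|\phi|^p$.
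\end{abstract}

\section{Introduction}

This paper is concerned with the lifespan of real valued solutions to the focusing semilinear wave equation
\begin{equation}
\label{eq:NLW}
\Box\phi=-|\phi|^{p-1}\phi,\quad \phi(0,x)=\phi_0(x),\quad \pa_t\phi(0,x)=\phi_1(x)
\end{equation}
in $\R^{1+d}$, where $\Box=-\pa_t^2+\Delta$, the data are compactly supported and the power $p>1$ is small.

For the companion equation $\Box\phi=-|\phi|^p$ the role of the power is well understood. John \cite{John} proved in $\R^{1+3}$ that every nonzero smooth solution with compactly supported data blows up if $1<p<1+\sqrt2$, whereas small solutions are global if $p>1+\sqrt2$. Kato \cite{Kato} obtained blow up in all dimensions for $p\leq\frac{d+1}{d-1}$ under a sign condition on the data. Strauss \cite{Strauss} conjectured that the general threshold is the positive root of $(d-1)p^2-(d+1)p-2=0$. This was confirmed in \cite{Glassey1}, \cite{Glassey2}, \cite{Sideris}, \cite{Schaeffer}, \cite{GLS}, \cite{YZ}, \cite{Zhou}.

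The existence part of this theory uses only the size of the nonlinearity and applies to \eqref{eq:NLW} as well. The blow up part does not, since it rests on the positivity of $|\phi|^p$. For the Hamiltonian equation \eqref{eq:NLW} there are two classical ways to detect blow up. One is the concavity method of Levine \cite{Levine}, which covers data of negative energy. The other, going back to Keller \cite{Keller}, is to choose data for which the solution keeps its sign, using the positivity of the fundamental solution in dimensions $d\leq3$. Neither applies to a small wave which changes sign. Much is known about the behavior of a solution once it does blow up (see \cite{AM}, \cite{MZ}, \cite{KSV}, and the recent work \cite{Zaag}). However, to our knowledge it has remained open whether the analogue of John's theorem holds for \eqref{eq:NLW}, and if so for which powers.

Our approach comes from the defocusing problem. In \cite{WY2}, \cite{WY3}, Wei and Yang multiplied a null conformal Killing field by a function of $t-x_1$, chosen according to the power $p$. Together with the reflection $x_1\to-x_1$, this gave them upper bounds on the potential energy for powers close to $1$. We observe that for the focusing sign the same family of multipliers yields lower bounds, which no global solution can satisfy. Our main result is the following.

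\begin{Thm}
\label{thm:blowup}
Let $d\geq2$ and $1<p\leq\frac{d+1}{d-1}$. Assume that $(\phi_0,\phi_1)\in H^1\times L^2(\R^d)$ is compactly supported and not identically zero. Then the solution of \eqref{eq:NLW} blows up in finite time, both in the future and in the past.
\end{Thm}

In three space dimensions the restriction on $p$ is necessary.

\begin{Thm}
\label{thm:global}
Let $d=3$ and $2<p<3$. There exist nonzero, spherically symmetric, compactly supported data $(\phi_0,\phi_1)\in H^1\times L^2(\R^3)$ for which the solution of \eqref{eq:NLW} exists for all $t\geq0$.
\end{Thm}

Some remarks are in order.

\begin{Remark}
The powers $p\geq3$ are covered by John's existence theorem. Hence in $\R^{1+3}$ all nonzero compactly supported solutions of \eqref{eq:NLW} blow up in the future if and only if $p\leq2$. In particular John's blow up theorem is false for the odd nonlinearity when $2<p<1+\sqrt2$.
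\end{Remark}

\begin{Remark}
We prove the optimality of $\frac{d+1}{d-1}$ only for $d=3$. In other dimensions the powers between $\frac{d+1}{d-1}$ and the Strauss exponent are left open. The proof of Theorem \ref{thm:blowup} is by contradiction, and we do not obtain a bound on the lifespan.
\end{Remark}

Let us now describe the ideas of the proofs. Put
\[
\alpha=\frac{(d-1)(p-1)}{2},\qquad G(t)=\int_{\R^d}|\phi(t,x)|^{p+1}dx .
\]
The range of Theorem \ref{thm:blowup} is $0<\alpha\leq1$. Suppose that $\phi$ is global. A concavity argument on hyperboloids shows that $G$ is integrable in time. This step is a forward version of the blow up criterion for the dilation functional in \cite{AM}, \cite{MZ}, \cite{KSV}. We then use the multiplier of Wei and Yang
\[
X=f(u)\big(u^2(\pa_t-\pa_1)+|y|^2(\pa_t+\pa_1)+2u\,y\cdot\nabla_y\big),\qquad u=t-x_1,\quad y=(x_2,\dots,x_d).
\]
For the focusing equation the associated energy is nonincreasing when $f$ decreases \emph{no faster} than $u^{\alpha-2}$. On the other hand, its potential part is $O(tG)$ when $f$ decreases \emph{at least as fast} as $u^{-1}$. The two requirements are compatible exactly when $\alpha\leq1$. If the conformal energy were negative at some time, we would get $G\geq c/t$, which is not integrable. So the conformal energy stays nonnegative, and this forces $tG$ to be integrable. Such decay is too fast for a nonzero free wave, and we deduce that $\phi$ scatters to zero. Finally the flux through null hyperplanes, which contains no potential term, shows that $\phi$ vanishes.

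The blow up in John's theorem is caused by the tail which an outgoing wave leaves behind it. When $p>2$ this tail has an expansion in powers of $t^{2-p}$, and only finitely many terms are dangerous. For the odd nonlinearity their coefficients have no sign. We cancel them by solving a finite dimensional control problem, in which the control is the radiation field. Here we borrow the convexification technique of geometric control theory (see \cite{Jurdjevic}).

\section{Preliminaries and notations}

We write $F(\phi)=|\phi|^{p-1}\phi$, $r=|x|$ and $\pa\phi=(\pa_t\phi,\nabla\phi)$. The norm of $L^q(\R^d)$ is denoted by $\|\cdot\|_q$. Indices are raised with the Minkowski metric $m=\mathrm{diag}(-1,1,\dots,1)$. We use the vector fields
\[
L=\pa_t+\pa_1,\quad \Lb=\pa_t-\pa_1,\quad S=t\pa_t+x\cdot\nabla,\quad \Omega_{0j}=t\pa_j+x_j\pa_t,\quad \Omega_{ij}=x_i\pa_j-x_j\pa_i .
\]

In both theorems $(d-2)p<d$, so $F$ is locally Lipschitz from $H^1$ to $L^2$. Hence \eqref{eq:NLW} has a unique maximal solution in $C(H^1)\cap C^1(L^2)$, which propagates with speed at most one. Its $H^1\times L^2$ norm tends to infinity at each finite endpoint of the interval of existence, and this is what we mean by blow up.

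The energy momentum tensor is
\[
T_{\mu\nu}=\pa_\mu\phi\,\pa_\nu\phi-\frac12m_{\mu\nu}\Big(\pa^\gamma\phi\,\pa_\gamma\phi-\frac{2}{p+1}|\phi|^{p+1}\Big).
\]
For a smooth vector field $X$ with deformation tensor $\pi^X=\frac12\mathcal{L}_Xm$ and a smooth function $\chi$, let
\[
J_\mu=T_{\mu\nu}X^\nu-\frac12\phi^2\pa_\mu\chi+\chi\phi\,\pa_\mu\phi .
\]
A compactly supported solution satisfies the energy identity
\begin{equation}
\label{eq:id}
-\frac{d}{dt}\int J_0\,dx=\int T^{\mu\nu}\pi^X_{\mu\nu}+\chi\big(\pa^\mu\phi\,\pa_\mu\phi-|\phi|^{p+1}\big)-\frac12\phi^2\,\Box\chi\ dx .
\end{equation}
Since $F(\phi)\in C(L^2)$, this is justified by mollifying in $x$. Taking $X=\pa_t$ and $\chi=0$ gives the conservation of $E=\frac12\|\pa\phi\|_2^2-\frac{1}{p+1}G$.

\emph{In Sections \ref{sec:weighted} and \ref{sec:blowup} we assume that $d\geq 2$, $0<\alpha\leq1$, and that $\phi$ has compactly supported data and is global in the future.} After a translation in time, $\phi$ is defined for $t\geq t_0$, where $t_0\geq2$, and
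\begin{equation}
\label{eq:supp}
\operatorname{supp}\phi(t)\subset\{r\leq t-1\}.
\end{equation}
In particular $u=t-x_1\geq1$ on the support. In these two sections the implicit constant in $A\les B$ may depend on $\phi$, but not on $t$.

\section{Weighted energy estimates for global solutions}
\label{sec:weighted}

We first show that the potential energy is integrable in time. The change of variables below is the one used in \cite{Tataru}.

\begin{Prop}
\label{prop:int}
It holds that $\int_{t_0}^\infty G(t)\,dt<\infty$.
\end{Prop}

\begin{proof}
Write $(t,x)=e^s\theta$, where $\theta$ lies on the unit hyperboloid $\mathbb{H}^d$ and $s>\log t_0$. Then $\psi=e^{\frac{d-1}{2}s}\phi$ solves
\begin{equation}
\label{eq:hyp}
\pa_s^2\psi-\Delta_{\mathbb{H}^d}\psi-\frac{(d-1)^2}{4}\psi=e^{(2-\alpha)s}F(\psi).
\end{equation}
By \eqref{eq:supp} we have $t\leq t^2-r^2=e^{2s}$ on the support. Thus $\psi$ is compactly supported in $\theta$, locally uniformly in $s$. It is locally $H^1$ in $(s,\theta)$, and the right hand side of \eqref{eq:hyp} is locally $L^2$. Solving the linear equation from a slice on which the energy is finite, we see that $\psi\in C(H^1(\mathbb{H}^d))\cap C^1(L^2(\mathbb{H}^d))$.

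Define, with all integrals over $\mathbb{H}^d$,
\[
M=\int\psi^2,\quad K=\int|\pa_s\psi|^2,\quad Q=\int|\nabla\psi|^2-\frac{(d-1)^2}{4}\psi^2,\quad W=e^{(2-\alpha)s}\int|\psi|^{p+1},
\]
and $\mathcal{E}=\frac12(K+Q)-\frac{1}{p+1}W$. The Poincar\'e inequality on $\mathbb{H}^d$ says that $Q\geq0$. Equation \eqref{eq:hyp} gives
\[
\mathcal{E}'=-\frac{2-\alpha}{p+1}W,\qquad M''=2K-2Q+2W=(p+3)K+(p-1)Q-2(p+1)\mathcal{E}.
\]
Suppose that $\mathcal{E}$ takes a negative value. From then on $M''$ has a positive lower bound, so $M>0$ and $M'>0$ for all large $s$. Since $(M')^2\leq4MK$, we also have $MM''\geq\frac{p+3}{4}(M')^2$. Then $M^{-\frac{p-1}{4}}$ is positive, concave and strictly decreasing on a half line, which is impossible.

Hence $\mathcal{E}\geq0$, and so $\int_{s_1}^\infty W\,ds<\infty$ for $s_1=1+\log t_0$. As $dx\,dt=e^{(d+1)s}d\theta\,ds$, this integral equals that of $|\phi|^{p+1}$ over $\{t^2-r^2\geq e^{2s_1}\}$. The rest of the support lies in $\{t\leq e^{2s_1}\}$.
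\end{proof}

The next identity is the computation of \cite{WY3}, carried out in general dimension and with the opposite sign of the nonlinearity. Put
\[
Z=yL\phi+u\nabla_y\phi,\qquad Y=u\Lb\phi+y\cdot\nabla_y\phi .
\]
For a smooth function $f$ on $(0,\infty)$, define
\[
H_f(t)=\int f(u)\Big(\frac12|Z|^2+\frac12|Y+(d-1)\phi|^2+\frac12\sum_{2\leq i<j}|\Omega_{ij}\phi|^2-\frac{u^2+|y|^2}{p+1}|\phi|^{p+1}\Big)dx .
\]

\begin{Prop}
\label{prop:H}
We have
\begin{equation}
\label{eq:H}
\frac{d}{dt}H_f=\int f'(u)|Z|^2-\frac{2u}{p+1}\big(uf'(u)+(2-\alpha)f(u)\big)|\phi|^{p+1}\,dx .
\end{equation}
\end{Prop}

\begin{proof}
In \eqref{eq:id} take $X=f(u)X_0$ and $\chi=(d-1)uf(u)$, where
\[
X_0=u^2\Lb+|y|^2L+2u\,y\cdot\nabla_y=(r^2-t^2)L+2uS .
\]
The second expression shows that $\pi^{X_0}=2u\,m$. The Minkowski gradient of $u$ is the null vector $-L$, so $\Box\chi=0$. The integrand on the right of \eqref{eq:id} is therefore
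\[
uf\Big(2T^\mu_{\ \mu}+(d-1)\big(\pa^\mu\phi\,\pa_\mu\phi-|\phi|^{p+1}\big)\Big)-f'\,T(L,X_0).
\]
The bracket equals $\big(\frac{2(d+1)}{p+1}-(d-1)\big)|\phi|^{p+1}=\frac{2(2-\alpha)}{p+1}|\phi|^{p+1}$. Using $m(L,X_0)=-2u^2$ and $\pa^\mu\phi\,\pa_\mu\phi=-L\phi\,\Lb\phi+|\nabla_y\phi|^2$, we find that
\[
T(L,X_0)=|Z|^2-\frac{2u^2}{p+1}|\phi|^{p+1}.
\]
This gives \eqref{eq:H} with $\int J_0\,dx$ in place of $H_f$.

To identify these two quantities, expand the squares to get
\[
T(\pa_t,X_0)=\frac12\Big(|Z|^2+Y^2+\sum_{2\leq i<j}|\Omega_{ij}\phi|^2\Big)-\frac{u^2+|y|^2}{p+1}|\phi|^{p+1}.
\]
Since $Y-u\pa_t\phi=-u\pa_1\phi+y\cdot\nabla_y\phi$, it follows that
\[
H_f-\int J_0\,dx=\frac{d-1}{2}\int f\,(-u\pa_1+y\cdot\nabla_y)(\phi^2)+\big((d-1)f+(uf)'\big)\phi^2\,dx .
\]
The right hand side vanishes after an integration by parts.
\end{proof}

Combining the two propositions, we improve the decay of $G$ by a full power of $t$.

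\begin{Prop}
\label{prop:conf}
Let $g(t)=t^2G(t)$. Then
\begin{align}
\label{eq:g}
&\int_{t_0}^\infty g(t)\,\frac{dt}{t}<\infty,\\
\label{eq:conf}
&\|S\phi+(d-1)\phi\|_2^2+\sum_{j}\|\Omega_{0j}\phi\|_2^2+\sum_{1\leq i<j}\|\Omega_{ij}\phi\|_2^2\les1+g(t).
\end{align}
\end{Prop}

\begin{proof}
Let $H^+$ be $H_f$ with $f\equiv1$. We claim that $H^+(t)\geq0$ for all $t\geq t_0$. Suppose instead that $H^+(t_1)<0$, and choose
\[
f(u)=\frac{\lambda}{\lambda+u}.
\]
For $\lambda$ large we have $H_f(t_1)<0$, because $\phi(t_1)$ is compactly supported. Moreover $f'<0$ and, since $\alpha\leq1$,
\[
uf'+(2-\alpha)f=(uf)'+(1-\alpha)f>0 .
\]
By Proposition \ref{prop:H}, $H_f$ is nonincreasing. On the support we have $|y|^2\leq t^2-x_1^2$, so that
\[
f(u)(u^2+|y|^2)\leq\frac{\lambda}{u}\big(u^2+u(t+x_1)\big)=2\lambda t .
\]
Hence for $t\geq t_1$,
\[
\frac{2\lambda t}{p+1}G(t)\geq-H_f(t)\geq-H_f(t_1)>0 .
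\]
This contradicts Proposition \ref{prop:int} and proves the claim.

Let $H^-$ be the quantity obtained from $H^+$ by the reflection $x_1\to-x_1$. It is nonnegative for the same reason. Adding the two identities \eqref{eq:H}, we get
\[
\frac{d}{dt}(H^++H^-)=-\frac{4(2-\alpha)}{p+1}\,tG .
\]
This implies \eqref{eq:g}, and shows that $H^++H^-$ is bounded. For the two choices of sign, the components of $Z$ are $\Omega_{0j}\phi\mp\Omega_{1j}\phi$ with $j\geq2$, while $Y=S\phi\mp\Omega_{01}\phi$. The left hand side of \eqref{eq:conf} is thus equal to
\[
H^++H^-+\frac{2}{p+1}\int(t^2+r^2)|\phi|^{p+1}dx\les1+g .\qedhere
\]
\end{proof}

\section{Blow up of the solutions with small power}
\label{sec:blowup}

We now prove Theorem \ref{thm:blowup}. By time reversal, it is enough to show that the global solution $\phi$ of the previous section is zero. We use repeatedly that
\begin{equation}
\label{eq:mass}
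d(p-1)\leq\frac{2d}{d-1}\leq4 .
\end{equation}

\medskip
\emph{Step 1: the nonlinearity is integrable in $L^2$.} By H\"older's inequality, \eqref{eq:supp} and \eqref{eq:mass},
\begin{equation}
\label{eq:L2}
\|\phi\|_2^2\les t^{\frac{d(p-1)}{p+1}}G^{\frac{2}{p+1}}\les g^{\frac{2}{p+1}} .
\end{equation}
Energy conservation gives $\|\pa\phi\|_2^2\les1+g$. The relations $(t^2-r^2)\pa_t=tS-\sum_jx_j\Omega_{0j}$ and $t\pa_j=\Omega_{0j}-x_j\pa_t$ allow us to control $t\,\pa\phi$ on $\{r\leq t/2\}$ by \eqref{eq:conf} and \eqref{eq:L2}. Altogether,
\begin{equation}
\label{eq:all}
\|\phi\|_2+\|\pa\phi\|_2+\sum_{1\leq i<j}\|\Omega_{ij}\phi\|_2+t\|\pa\phi\|_{L^2(r\leq t/2)}\les(1+g)^{\frac12}.
\end{equation}

Define $\sigma\in(0,1)$ and $\beta$ by
\[
\frac{1}{2p}=\frac{1-\sigma}{p+1}+\sigma\Big(\frac12-\frac1d\Big),\qquad \beta=\frac{p\sigma}{d}=\frac{p-1}{d+2-p(d-2)} .
\]
Then $0<\beta\leq\frac12$ by \eqref{eq:mass}. The Gagliardo--Nirenberg inequality reads $\|h\|_{2p}\les\|h\|_{p+1}^{1-\sigma}\|\nabla h\|_2^\sigma$ on $\R^d$. By a partition of unity it also holds on the cylinder $\R\times\mathbb{S}^{d-1}$, with $\|h\|_{H^1}$ in place of $\|\nabla h\|_2$.

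Let $\vartheta$ be a smooth cutoff, equal to $0$ on $[0,\frac14]$ and to $1$ on $[\frac12,\infty)$. We apply the inequality on the cylinder to $\vartheta(r/t)\phi$, written in polar coordinates. On its support $dx$ is comparable to $t^{d-1}dr\,d\omega$. Since $\frac{1}{2p}-\frac{1-\sigma}{p+1}-\frac\sigma2=-\frac\sigma d$, estimate \eqref{eq:all} yields
\[
\|\vartheta(r/t)\phi\|_{2p}\les t^{-\frac{(d-1)\sigma}{d}}G^{\frac{1-\sigma}{p+1}}(1+g)^{\frac\sigma2}.
\]
For $(1-\vartheta(r/t))\phi$, the Euclidean inequality and \eqref{eq:all} give the same bound with the better factor $t^{-\sigma}$. Note that $\frac{p(1-\sigma)}{p+1}=\frac12-\frac{(d-2)\beta}{2}$. Taking the $p$-th power and inserting $G=t^{-2}g$, we obtain
\[
\|F(\phi)\|_2\les t^{-1-\beta}(1+g)^{\frac12+\beta}\leq t^{-1-\beta}(1+g).
\]
By \eqref{eq:g} the right hand side is integrable on $[t_0,\infty)$.

\medskip
\emph{Step 2: the solution scatters to zero.} Let $D=\sqrt{-\Delta}$ and $z=D\phi+i\pa_t\phi$. Then $\pa_tz=-iDz+iF(\phi)$. By Step 1, $e^{itD}z(t)$ converges in $L^2$ to some $z_+$. Let $\Pi_k$ be the Fourier projection onto frequencies at most $k$. As $D\phi=\operatorname{Re}z$, we have
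\[
\|\Pi_kD\phi(t)\|_2^2=\frac12\|\Pi_kz_+\|_2^2+\frac12\operatorname{Re}\int\big(e^{-itD}\Pi_kz_+\big)^2dx+o(1).
\]
The integral tends to zero by Parseval's formula and the Riemann--Lebesgue lemma.

By \eqref{eq:g} there are times $t_n\to\infty$ with $g(t_n)\to0$. Along this sequence the left hand side is at most $k^2\|\phi(t_n)\|_2^2$, which tends to zero by \eqref{eq:L2}. Hence $\Pi_kz_+=0$ for all $k$, that is, $z_+=0$. We conclude that
\begin{equation}
\label{eq:zero}
\|\pa\phi(t_n)\|_2^2+G(t_n)\to0 .
\end{equation}

\medskip
\emph{Step 3: the flux through null hyperplanes.} Take $X=h(u)L$ and $\chi=0$ in \eqref{eq:id}, with $h$ smooth and bounded. Since $T(L,L)=|L\phi|^2$, we have
\[
\frac{d}{dt}\int h(u)\,T(\pa_t,L)\,dx=\int h'(u)|L\phi|^2dx .
\]
By \eqref{eq:zero}, the integral on the left tends to zero along $t_n$. The choice $h\equiv1$ then shows that $\int T(\pa_t,L)\,dx=0$ at all times.

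Next choose $h=1$ for $u\leq2t_0$ and $h'<0$ for $u>2t_0$. By \eqref{eq:supp}, $h=1$ on the support at time $t_0$, so the integral on the left vanishes at $t_0$ as well. Therefore
\[
\int_{t_0}^\infty\int|h'(u)|\,|L\phi|^2\,dx\,dt=0 .
\]
Thus in the region $\{u>2t_0\}$ the solution is constant along the integral curves of $L$. These curves meet $\{t=t_0\}$ outside the support. Hence $\phi=0$ where $t-x_1>2t_0$, and by reflection also where $t+x_1>2t_0$. For $t>2t_0$ the two regions cover all of $\R^d$. Uniqueness backward in time gives $\phi\equiv0$, and Theorem \ref{thm:blowup} is proved.

\section{Global solutions in three space dimensions}

In this section we prove Theorem \ref{thm:global}. Let $d=3$, $2<p<3$ and $\nu=p-2$. Let $n$ be the least integer with $n\geq2$ and $n\nu>\frac{3-p}{p-1}$. Put $b=n\nu$. Then
\begin{equation}
\label{eq:b}
\delta:=b(p-1)-(3-p)>0,\qquad b<p-1 .
\end{equation}
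The last inequality follows from $p<3$ if $n=2$, and from $b\leq\frac{3-p}{p-1}+\nu<1+\nu$ if $n>2$.

From now on $u=t-r$ and $v=t+r$. We look for a solution $\phi=\kappa\psi/r$, where $\kappa^{p-1}=2^{3-p}\nu$ and $\psi$ vanishes on the axis $u=v$. The equation becomes
\begin{equation}
\label{eq:radial}
\pa_u\pa_v\psi=\nu(v-u)^{1-p}F(\psi).
\end{equation}
If we replace $v-u$ by $v$ and set $V=v^{-\nu}$, this turns into $\pa_u\pa_VP=-F(P)$, with null infinity located at $V=0$. We first study this model to order $n$ in $V$.

\subsection{A control problem at null infinity}

Let $\pi_0,\pi_1$ be polynomials in $V$ of degree at most $n$. A \emph{bridge} from $\pi_0$ to $\pi_1$ is a Lipschitz function $P$ on some rectangle $[u_0,u_1]\times[0,V_0]$, with $\pa_VP$ continuous, such that $P(u_0,\cdot)=\pi_0$, $P(u_1,\cdot)=\pi_1$ and
\begin{equation}
\label{eq:bridge}
\pa_VP(u,V)-\pi_0'(V)+\int_{u_0}^uF(P(u',V))\,du'=O(V^n)\quad\text{uniformly in }u .
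\end{equation}
Bridges can be translated in $u$ and concatenated. If $P$ is a bridge, then so is $-P$.

For $\xi\in\R^n$ write $\xi[V]=\xi_1V+\dots+\xi_nV^n$. For a function $H$ which is smooth near $0$, let $A[H]$ be the vector field on $\R^n$ with components
\[
A[H]_j(\xi)=-\frac1j\times\big(\text{the coefficient of }V^{j-1}\text{ in }H(\xi[V])\big).
\]
The $j$-th component is a polynomial in $\xi_1,\dots,\xi_{j-1}$, so the flow is complete. For $c\neq0$ let $A_c=A[F(c+\cdot)]$. If $R(u)$ is Lipschitz and has no zeros, and if
\begin{equation}
\label{eq:ode}
\xi'(u)=A_{R(u)}(\xi(u)),
\end{equation}
then $P=R(u)+\xi(u)[V]$ is a bridge by Taylor's formula. We regard $R$ as a control. The system \eqref{eq:ode} is singular at $R=0$, so the main point in the next proof is to let $R$ change sign.

\begin{Prop}
\label{prop:control}
Let $c\neq0$. The set of $\xi\in\R^n$ for which there is a bridge from $0$ to $c+\xi[V]$ is dense in $\R^n$.
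\end{Prop}

\begin{proof}
Denote the closure of this set by $\Sigma_c$. Using \eqref{eq:ode} with $R$ linear on a very short interval, we see that $\Sigma_c$ depends only on the sign of $c$. Using it with $R$ constant, we see that $\Sigma_c$ is invariant under the forward flow of $A_c$.

\smallskip
\emph{Starting from zero.} Let $Q(z)=1+Q_1z+\dots+Q_nz^n$, where $-j(1+jp)Q_j$ is defined recursively as the coefficient of $z^{j-1}$ in $Q(z)^p$. Then $P=uQ(u^pV)$, $0\leq u\leq\ell$, is a bridge from $0$ to $\ell+\xi[V]$ with $\xi=O(\ell^{1+p})$. Letting $\ell\to0$ gives $0\in\Sigma_1$.

\smallskip
\emph{Changing sign.} Let $\pi=1+\xi[V]$ with $\xi_1\neq0$. We construct, for small $\ell>0$, a bridge from $\pi$ to a polynomial $\pi-2+O(\ell)$. The idea is to use the value $s$ of $P$ as independent variable.

Let $[\,\cdot\,]_n$ denote the Taylor polynomial of degree $n$ at $V=0$, and let $\theta$ be a polynomial of degree at most $n$ close to $\pi$. For $|s|\leq2$ we seek polynomials $W(s,\cdot)$, $q(s,\cdot)$ of degree at most $n$ with
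\[
\pa_sW=-\Big[\frac{\pa_VW}{q}\Big]_n,\qquad \pa_sq=\ell F(s)\Big[\frac{\pa_VW}{q}\Big]_n,\qquad W(0,\cdot)=\theta,\quad q(0,\cdot)=\theta' .
\]
This is a system of ordinary differential equations for the coefficients. It is smooth in the unknowns as long as $q(s,0)\neq0$, continuous in $s$, and smooth in $s\neq0$. For $\ell=0$ the solution is $W=\theta(V)-s$, $q=\theta'(V)$, and $\theta'(0)\neq0$. Hence for small $\ell$ the solution exists on $|s|\leq2$ and depends smoothly on $(\ell,\theta)$. It satisfies
\[
\pa_sW=-1+O(\ell),\qquad \pa_sq=-\ell F(s)\,\pa_sW,\qquad \pa_VW+q\,\pa_sW=O(V^{n+1}).
\]
For $0\leq u\leq2\ell$ and small $V$, define a $C^1$ function $P$ by $u=\ell W(P,V)$. Implicit differentiation gives
\[
\pa_VP=q(P,V)+O(V^{n+1}),\qquad \pa_u\big(q(P,V)\big)=-F(P).
\]
Thus \eqref{eq:bridge} holds with $\pa_VP(0,V)$ in place of $\pi_0'$.

The end values of $P$ solve $W=0$ and $W=2$ respectively. They are close to $\pm1$, hence smooth in $(V,\ell,\theta)$, and they reduce to $\theta$ and $\theta-2$ when $\ell=0$. By the implicit function theorem we may choose $\theta=\pi+O(\ell)$ so that $[P(0,\cdot)]_n=\pi$. Then $[P(2\ell,\cdot)]_n=\pi-2+O(\ell)$. Finally we subtract from $P$ the linear interpolation in $u$ of the two Taylor remainders. This affects \eqref{eq:bridge} only by $O(V^n)$ and produces the desired bridge.

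It follows that every $\xi\in\Sigma_1$ with $\xi_1\neq0$ belongs to $\Sigma_{-1}$. The first component of $A_1$ is $-1$, so such points are dense in $\Sigma_1$. Hence $\Sigma_1\subset\Sigma_{-1}$, and the symmetry $P\to-P$ gives the reverse inclusion. All the sets $\Sigma_c$ are therefore equal to one closed set $\Sigma$, which contains $0$.

\smallskip
\emph{Convexification.} Consider the functions $H$ such that $\Sigma$ is invariant under the forward flow of $A[H]$. They form a convex cone by the Lie product formula, and this cone is closed under convergence of the Taylor coefficients at $0$. It contains $F(c+\cdot)$ for all $c\neq0$. As $c\to+\infty$,
\[
c^{-p}F(\pm c+z)\to\pm1,\qquad \frac{F(c+z)+F(-c+z)}{2pc^{p-1}}\to z .
\]
So the cone contains $H(z)=a+z$ for every $a\in\R$. The corresponding system is
\[
\xi_1'=-a,\qquad j\xi_j'=-\xi_{j-1}\quad(2\leq j\leq n).
\]
Let $\xi(0)=0$ and let $a=a(u)$ be piecewise constant. Then $\xi(1)\in\Sigma$, and $\xi_j(1)$ is a nonzero multiple of $\int_0^1(1-u)^{j-1}a(u)\,du$. These $n$ moments can be prescribed arbitrarily, so $\Sigma=\R^n$.
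\end{proof}

\subsection{The approximate solution}

Let $N$ be a large constant. In what follows the implicit constants are independent of $N$ and of the functions $\rho$, $\eta$ introduced below. Let $\mathcal{B}_1$ be the set of continuous functions $\rho:[1,\infty)\to[-\frac12,\frac12]$ which vanish on $[1,N]$, with the topology of locally uniform convergence. For $\rho\in\mathcal{B}_1$ put
\[
R(u)=u^{-b}(1+\rho(u)),\qquad u\geq1 .
\]
We solve \eqref{eq:ode} backward from infinity, one component at a time, with limit $\xi(\infty)=(0,\dots,0,-1)$. We claim that this is possible and that
\begin{equation}
\label{eq:xi}
|\xi_j(u)-\xi_j(\infty)|\les u^{-b+j\nu-\delta},\qquad 1\leq j\leq n .
\end{equation}
Indeed, if this holds for all indices $i<j$, then $|\xi_i|\les Ru^{i\nu}$ for these indices. By homogeneity,
\[
|A_R(\xi)_j|\les R^pu^{(j-1)\nu}\les u^{-1-b+j\nu-\delta},
\]
which is integrable at infinity and gives \eqref{eq:xi} for $j$. By dominated convergence $\xi$ depends continuously on $\rho$. For the same reason $\zeta(\rho):=\xi(1)$ tends to $\zeta_*:=\zeta(0)$ as $N\to\infty$, uniformly in $\rho\in\mathcal{B}_1$. Since $n\geq2$, the first component of $\zeta_*$ is $\int_1^\infty u^{-bp}du\neq0$.

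We next connect this tail to zero. The $j$-th component of $\pa_cA_c(\zeta_*)$, $c>0$, is a linear combination of $F'(c),\dots,F^{(j)}(c)$ in which $F^{(j)}(c)$ has a nonzero coefficient. As $p$ is not an integer, these $n$ components are linearly independent functions of $c\in(1,2)$. We can therefore pick $\beta_1,\dots,\beta_n\in C_c^\infty(-1,0)$ so that the vectors
\begin{equation}
\label{eq:basis}
\int_{-1}^0\beta_i(s)\,\pa_cA_c(\zeta_*)\big|_{c=1-s}\,ds,\qquad 1\leq i\leq n,
\end{equation}
form a basis of $\R^n$. For small $\lambda\in\R^n$ extend $R$ to $[1-\ell,1]$ by
\[
R(1+\ell s)=1-s+\sum_i\lambda_i\beta_i(s),\qquad -1\leq s\leq0 .
\]
Let $\Xi(\zeta,\lambda)$ be the value at $1-\ell$ of the solution of \eqref{eq:ode} with $\xi(1)=\zeta$. The columns of $\pa_\lambda\Xi(\zeta_*,0)$ are $-\ell$ times the vectors \eqref{eq:basis}, up to $O(\ell^2)$. Fix $\ell$ so small that this matrix is invertible.

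By Proposition \ref{prop:control} there are an arbitrarily small $\lambda_*$ and a bridge from $0$ to $2+\xi^0[V]$, where $\xi^0=\Xi(\zeta_*,\lambda_*)$. We fix this bridge and place it on an interval $[u_0,1-\ell]$. By the implicit function theorem, for $N$ large the equation $\Xi(\zeta(\rho),\lambda)=\xi^0$ has a solution $\lambda$ near $\lambda_*$ which depends continuously on $\rho$, and $R\geq\frac12$ on $[1-\ell,1]$.

We now define $P=P_\rho$ to be the fixed bridge for $u_0\leq u\leq1-\ell$, and $R(u)+\xi(u)[V]$ for $u\geq1-\ell$. Then $P(u_0,\cdot)=0$, and $P$, $\pa_VP$ depend continuously on $\rho$. The difference $P(u,V)-P(u,0)$ is locally Lipschitz, uniformly in $\rho$. Put $\langle u\rangle=1+|u|$ and
\[
\mathcal{D}=\{(u,v):v\geq N,\ u_0\leq u\leq v\}.
\]
On $\mathcal{D}$, with $V=v^{-\nu}$, we have
\begin{equation}
\label{eq:P}
|P|\les\langle u\rangle^{-b},\qquad \Big|\pa_VP+\int_{u_0}^uF(P)\,du'\Big|\les v^{-b}\int_{u_0}^v\langle u'\rangle^{b-bp}du' .
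\end{equation}
For $u\leq1$ this follows from \eqref{eq:bridge}. For $1\leq u\leq v$ we have $|\xi_j|\les Ru^{j\nu}$ for all $j\leq n$, by \eqref{eq:xi}. This gives the first bound. It also shows that $F(P)$ differs from its Taylor polynomial of degree $n-1$ in $V$ by $O(R^p(u^\nu V)^n)$. Indeed this is Taylor's formula when $u^\nu V$ is small, and otherwise each term is $O(R^p)$. Integrating in $u$ gives the second bound.

\subsection{The fixed point argument}

Let $\mathcal{B}_2$ be the set of continuous functions $\eta$ on $\mathcal{D}$ with $|\eta|\leq v^{-b}$, again with locally uniform convergence. For $(\rho,\eta)\in\mathcal{B}_1\times\mathcal{B}_2$ put
\[
\psi(u,v)=P_\rho(u,v^{-\nu})+\eta(u,v).
\]
We truncate $\psi$ near the axis. Let $\bar\psi=\psi$ for $u\leq v/2$. For $u>v/2$ let $\bar\psi$ be the number closest to $\psi$ such that
\begin{equation}
\label{eq:cut}
|\bar\psi|\leq4(v-u)u^{-1-b}.
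\end{equation}
Define
\[
\mu(u,v)=\nu\int_{u_0}^u(v-u')^{1-p}F(\bar\psi(u',v))\,du' .
\]

We compare $\mu$ with $\pa_vP=-\nu v^{1-p}\pa_VP$. For $u\leq v/2$,
\[
\big|(v-u)^{1-p}F(\bar\psi)-v^{1-p}F(P)\big|\les v^{1-p}\big(v^{-1}\langle u\rangle^{1-bp}+v^{-b}\langle u\rangle^{b-bp}\big).
\]
For $u>v/2$ both terms on the left are $O(v^{1-p-bp})$, by \eqref{eq:cut} and \eqref{eq:P}. Integrating in $u$ and using the second bound in \eqref{eq:P}, we find that
\begin{equation}
\label{eq:mu}
|\mu-\pa_vP|\les v^{1-p}\big(v^{-1}+v^{-b}+v^{1-bp}\big)\log v\les v^{-1-b-\epsilon},
\end{equation}
where $\epsilon=\frac12\min\{p-1-b,\nu,\delta\}$ is positive by \eqref{eq:b}.

Let $\vartheta:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Define
\begin{align*}
\tilde\eta(u,v)&=-\int_v^\infty(\mu-\pa_vP)(u,v')\,dv'=P(u,0)-P(u,v^{-\nu})-\int_v^\infty\mu(u,v')\,dv',\\
\tilde\rho(u)&=-\vartheta\Big(\frac uN\Big)\Big(1+u^b\Big(\sum_{j=1}^n\xi_j(u)u^{-j\nu}+\tilde\eta(u,u)\Big)\Big),
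\end{align*}
with $\tilde\rho=0$ on $[1,N]$. Estimates \eqref{eq:mu} and \eqref{eq:xi} give
\[
|\tilde\eta|\les N^{-\epsilon}v^{-b},\qquad |\tilde\rho|\les N^{-\epsilon}.
\]
So for $N$ large the map $(\rho,\eta)\mapsto(\tilde\rho,\tilde\eta)$ sends the closed convex set $\mathcal{B}_1\times\mathcal{B}_2$ into itself. It is continuous by dominated convergence. The second formula for $\tilde\eta$ shows that $\tilde\eta$ is locally Lipschitz, uniformly in $(\rho,\eta)$, and then the same holds for $\tilde\rho$. The image is thus relatively compact, and the Schauder--Tychonoff theorem provides a fixed point.

At this fixed point $\psi$ is locally Lipschitz, $\pa_v\psi=\mu$, and $\psi=\mu=0$ on $\{u=u_0\}$. The equation $\rho=\tilde\rho$ says that $\psi(u,u)=0$ for $u\geq2N$. If $v\geq4N$ and $v/2<u\leq v'\leq v$, then by \eqref{eq:xi} and \eqref{eq:mu},
\[
|\mu(u,v')|\leq\big(b+O(N^{-\epsilon})\big)u^{-1-b}\leq4u^{-1-b}.
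\]
Integrating in $v'$ from the axis, we see that $\psi$ itself obeys \eqref{eq:cut}. Hence $\bar\psi=\psi$ for $v\geq4N$, and $\psi$ solves \eqref{eq:radial} there. Its extension by zero to $u<u_0$ is still a solution.

For $t\geq4N$ the function $\phi=\kappa\psi/r$ is therefore locally bounded and supported in $\{r\leq t-u_0\}$. The odd extension of $r\phi$ is a locally Lipschitz solution of the one dimensional wave equation with the locally bounded source $rF(\phi)$. By d'Alembert's formula it lies in $C(H^1(\R))\cap C^1(L^2(\R))$. This means that $\phi\in C(H^1(\R^3))\cap C^1(L^2(\R^3))$ solves $\Box\phi=-F(\phi)$ for all $t\geq4N$. It is not zero, because $\psi(1,v)\to R(1)=1$ as $v\to\infty$. A translation in time completes the proof of Theorem \ref{thm:global}.

\end{document}
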